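# Short paths for factorizations and the quasipositivity problem

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give an algorithm that decides whether a braid, on any number of strands, is quasipositive. More generally, we show that a solvable system of quadratic equations in a mapping class group has a solution of computably bounded length. We regard a factorization as a path and count the steps that the equation does not prescribe. We bound these steps one level of subsurfaces at a time. As applications, we decide Stein fillability for planar open books and compute commutator length in mapping class groups.

## 1. Introduction

Factorizations of mapping classes have long been used to describe objects in dimension four. A braid is *quasipositive* if it is a product of conjugates of the generator $\sigma_1$. Rudolph showed that closures of such braids bound pieces of complex curves [Rud], and Orevkov made quasipositivity a basic test in the study of Hilbert's sixteenth problem [Or1]. In the same way, products of right-handed Dehn twists describe Stein fillings [LP, AO].

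The *quasipositivity problem* asks for an algorithm that recognizes quasipositive braids. The exponent sum determines the number of factors, but gives no control over the conjugating elements. Orevkov solved the problem for 3-braids [Or2], for exponent sum two [Or3], and for 4-braids of exponent sum three [Or4]. To our knowledge it has remained open for every braid group on four or more strands.

A related viewpoint appears in the work of Castro, Islambouli, Min, Sakallı, Starkston and Wu [CIMSSW], who encode a factorization as a path in their contact cut graph. Edges of type 1 are the twists, and edges of type 0 change the arc system between twists. The number of type 0 edges is their measure of complexity. A diffeomorphism carries one sequence of slides to another [CIMSSW, Lemma 4.2], so part of a path can be altered and the rest carried along.

From this point of view, the quasipositivity problem asks for a computable bound on the unprescribed steps of *some* path. To obtain one, we first allow a step to be an arbitrary change inside a subsurface. We then alter the path so as to trade these steps for boundedly many steps in smaller subsurfaces. The argument applies to any *quadratic* system, meaning one in which every variable occurs exactly twice.

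**Theorem 6.2.** *There is a computable function $f$ with the following property. If a quadratic system of length $n$ over $\mathrm{Mod}(S)$ has a solution, then it has a solution in which every variable has word length at most $f(S,n)$. Hence solvability is decidable, uniformly in $S$.*

Here $S$ is a compact connected oriented surface, possibly with boundary and marked points, of complexity $\xi(S)\ge1$. Our main application is the following.

**Corollary 7.1.** *There is an algorithm which, given $n$ and $\beta\in B_n$, decides whether $\beta$ is quasipositive.*

The theorem also applies to Dehn twists.

**Corollary 7.2.** *Let $F$ be a surface with boundary. Given $\varphi\in\mathrm{Mod}(F)$ and $k$, one can decide whether $\varphi$ is a product of $k$ right-handed Dehn twists. If $F$ has genus at most one, one can decide whether $\varphi$ is a product of any number of them.*

**Corollary 7.3.** *One can decide whether the contact manifold supported by a given planar open book is Stein fillable.*

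The simplest quadratic equation is the conjugacy problem. It was solved by Garside for braids [Gar] and by Hemion for mapping classes [Hem], and linear bounds on conjugators are due to Masur–Minsky [MM2] and Tao [Tao]. Quadratic equations are also known to be decidable in hyperbolic groups [Ols, GL] and in right-angled Artin groups [DM]. By contrast, the Kirby–Thompson invariant, which also counts type 0 edges, is not computable [DKLR].

We borrow several techniques. Our diagrams on surfaces follow Culler [Cul] and Ol'shanskii [Ols]. Filtering by the complexity of subsurfaces is close to the factored spaces of [BHS], and the cancellation argument of Section 4 resembles that of [CLM].

### 1.1 Outline

Section 2 fixes conventions and recalls what we need about curve graphs. In Section 3 we define paths of each level. In Section 4 we split a closed path into blocks, each belonging to a single subsurface. In Section 5 we find short solutions to the equations that arise in one subsurface. Section 6 proves the main theorem, and Section 7 contains applications and questions.

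## 2. Background

### 2.1 Equations

Let $S$ have genus $g$, with $b$ boundary circles and $p$ marked points. Assume $\xi(S)=3g-3+b+p\ge1$. The group $G=\mathrm{Mod}(S)$ fixes the boundary pointwise and may permute the marked points. Let $A$ be a standard finite symmetric generating set of twists and half twists [FM].

An *equation* has the form $W=1$, where $W$ is a word in variables, their inverses, and group elements called *coefficients*. A finite system is *quadratic* if each variable occurs exactly twice in the whole system, with either sign. Its *length* is its total number of symbols when the coefficients are spelled in $A$.

Throughout, **bounded** means bounded above by a computable function of the topological type of $S$ and of the numerical parameters in the statement at hand. We will fix finitely many orbit and coset representatives. These can be found by enumeration, since equality of mapping classes and isotopy of curves are decidable, and orbits are distinguished by topological type.

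### 2.2 Domains and curve graphs

A *domain* is the isotopy class of a connected subsurface $Y\subset S$ such that:

- no circle of $\partial Y$ bounds a disk with fewer than two marked points;
- either $\xi(Y)\ge1$, or $Y$ is an annulus without marked points.

The *level* of $Y$ is $\xi(Y)$ in the first case and $0$ in the second. We allow $Y=S$, as well as annuli parallel to $\partial S$. For an annulus, $\partial Y$ means its core.

Let $H_Y\le G$ be the stabilizer of $Y$. Let $K_Y$ be the subgroup generated by twists about curves in $Y$, including its boundary curves. Two distinct domains of the same level cannot be nested, so they are either disjoint or *overlap*. If $Y$ and $Z$ are disjoint, then $K_Y$ and $K_Z$ commute.

Glue a one-holed torus to each circle of $\partial S$ to obtain $\widehat S$. The group $G$ acts on curves in $\widehat S$. Each domain $Y$ has a curve graph $\mathcal C(Y)$ and a subsurface projection $\pi_Y$, defined on the curves of $\widehat S$ that *cut* $Y$ [MM2]. If $Y$ and $Z$ overlap, then $\partial Z$ cuts $Y$. For sets of curves, write
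$$d_Y(\nu,\nu')=\operatorname{diam}\big(\pi_Y(\nu)\cup\pi_Y(\nu')\big).$$

We use the following results. A *universal* constant is one independent of the surface.

**(F1)** For $\xi(Y)\ge1$, the graph $\mathcal C(Y)$ is connected and $\delta$-hyperbolic, with $\delta$ universal [MM1, HPW].

**(F2)** The distance $d_Y(v,v')$ is at most a universal linear function of $i(v,v')$. If $Y$ is an annulus with twist $T$ and $v$ cuts $Y$, then $d_Y(v,T^nv)$ is at least $|n|$ minus a universal constant [MM2].

**(F3)** If every vertex of a geodesic in $\mathcal C(Y)$ cuts a proper subdomain $V$, then the geodesic has universally bounded projection to $\mathcal C(V)$ [MM2, Web].

**(F4)** The stable translation length of a pseudo-Anosov class on $\mathcal C(Y)$ is at least a universal positive constant times $\chi^{-2}$. Here $\chi$ is the Euler characteristic of $Y$ with its marked points removed [MM1, GT].

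**(F5)** A mapping class acting trivially on homology mod 3 is *pure*: after cutting along an invariant multicurve, it preserves each piece and is trivial or pseudo-Anosov there. A pure periodic class is trivial [Iva].

We also use two standard facts about $\delta$-hyperbolic graphs [CDP].

**(H1)** For each $n$ there is a computable $\kappa$ with the following property. In a geodesic polygon with at most $n$ sides, a side of length $\ell$ contains a segment of length at least $\ell/n-\kappa$ that is *matched* with a segment of another side. Matched segments have equal length, run in opposite directions around the polygon, and have corresponding points within $\kappa$ of each other.

This follows from tree approximation, since a closed path in a tree crosses each edge equally often in both directions.

**(H2)** Suppose an isometry $\phi$ has stable translation length larger than a suitable universal multiple of $\delta$. If $\phi$ moves each of $v,v'$ by at most $D$, then $d(v,\phi^iv')\le 3D+O(\delta)$ for some $i$.

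Indeed, both points lie within $D+O(\delta)$ of a quasi-axis of $\phi$.

## 3. Paths and their levels

Choose one *standard* domain in each $G$-orbit. There are finitely many.

**Definition 3.1.** A *$j$-letter* is an element of $A$, or an element of $K_Y$ for a specified standard domain $Y$ of level at most $j$. It is a *top* letter if $Y$ has level exactly $j$. The $(-1)$-letters are the elements of $A$.

Choose a finite set $\mu$ of curves that fills $\widehat S$. We require that, for each standard $Y$, the set $\mu$ contains $\partial Y$ and contains curves filling each component of $\widehat S\setminus Y$ of positive complexity. For $h\in H_Y$, define the *displacement*
$$\|h\|_Y=d_Y(\mu,h\mu).$$
It is subadditive on $H_Y$.

A word $x_1\cdots x_N$ in $j$-letters determines prefixes $p_i=x_1\cdots x_i$, with $p_0=1$, and a *path* $\mu_i=p_i\mu$. If $x_i\in K_{Y_i}$ is a top letter, we call $i$ a *top index*. Its *domain* is
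$$Z_i=p_{i-1}Y_i=p_iY_i.$$
Both $\mu_{i-1}$ and $\mu_i$ contain $\partial Z_i$.

**Lemma 3.2.** *There is a bounded constant $c\ge1$ such that the following hold for every domain $Z$ of level $j$ and every path in $j$-letters.*

1. *If two translates of $\mu$ share a curve that cuts $Z$, their $d_Z$-distance is at most $c$.*
2. *We have $d_Z(\mu_{i-1},\mu_i)\le c$, unless $i$ is a top index with $Z_i=Z$.*

*Proof.* By (F2), every translate of $\mu$ has projection of bounded diameter in every domain. This gives (1).

For (2), translate by $p_{i-1}^{-1}$. The case $x_i\in A$ follows from (F2). Otherwise $x_i\in K_Y$, where $Y\ne Z$ and the level of $Y$ is at most that of $Z$. Then $Z$ is cut either by $\partial Y$ or by one of the chosen curves in the complement of $Y$. All these curves are fixed by $x_i$, so (1) applies. ∎

The next lemma lowers the level of a letter with small displacement.

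**Lemma 3.3.** *Let $Y$ be standard of level $j$. An element $k\in K_Y$ with $\|k\|_Y\le D$ is a product of boundedly many $(j-1)$-letters.*

*Proof.* For $j=0$ this follows from (F2). For $j\ge1$, the group $K_Y$ acts on the connected graph $\mathcal C(Y)$ with finite quotient. Following a geodesic from a base vertex to its image, we write $k$ as a product of boundedly many factors. Each factor lies in a fixed finite set or stabilizes one of finitely many fixed vertices $v$.

Up to one of finitely many further factors, an element stabilizing $v$ is a product of powers of the twists about $v$ and $\partial Y$, and of elements of $K_{Y'}$. Here $Y'$ runs over the at most two components of $Y\setminus v$ of positive complexity. All the domains involved have level less than $j$, and each is a fixed translate of a standard domain. ∎

## 4. Cancellation along a closed path

In this section $j\ge 0$, and $x_1\cdots x_N=1$ is a word in $j$-letters. Index $i$ lies between *positions* $i-1$ and $i$ of the path. The *span* of a set $B$ of indices is the interval of positions $[\min B-1,\max B]$.

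**Proposition 4.1.** *The top indices can be partitioned into blocks $B_1,\dots,B_r$ with the following properties, where $D=(3N)^Nc$.*

1. *All indices in a block $B$ have the same domain $Z(B)$.*
2. *If $s<t$ and an index of $B_t$ lies between two indices of $B_s$, then $Z(B_s)$ and $Z(B_t)$ are distinct and disjoint.*
3. *If $B=\{i_1<\dots<i_m\}$ has domain $Z$, then*
$$d_Z(\mu_{i_1-1},\mu_{i_m})\le D,\qquad d_Z(\mu_{i_a},\mu_{i_{a+1}-1})\le D\quad(1\le a<m).$$

*Proof.* We remove the blocks one at a time. Put $D_s=(3N)^sc$. Suppose that $B_1,\dots,B_{s-1}$ have been removed and satisfy (3) with $D_{s-1}$ in place of $D$. Call the remaining top indices *live*.

A *run* is a maximal set of live indices with a common domain $Z$, such that no live index between two of them has domain overlapping $Z$. Each block will be a run at the time of its removal. This ensures (1) and (2).

Call a position *$Z$-free* if it is not interior to the span of a removed block with domain $Z$. The positions $0$ and $N$ are $Z$-free. By (2), so are the two positions adjacent to any live index whose domain equals or overlaps $Z$. We claim:

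$(*)$ *If $u\le v$ are $Z$-free and no live index between them has domain $Z$, then $d_Z(\mu_u,\mu_v)\le ND_{s-1}$.*

By (2), the spans of removed blocks with domain $Z$ are nested or have disjoint interiors. We can therefore cover $[u,v]$ by the maximal such spans and by single steps. Each span contributes at most $D_{s-1}$, and each step contributes at most $c$ by Lemma 3.2. This proves $(*)$.

We next find a run $R$ with domain $Z$, together with $Z$-free positions $u<v$, such that $d_Z(\mu_u,\mu_v)\le c$ and $R$ is exactly the set of live indices between $u$ and $v$ with domain $Z$.

If no two runs have the same domain, take any run, with $u=0$ and $v=N$. This works because $\mu_0=\mu_N$.

Otherwise, choose distinct runs $R'$ and $R''$ with a common domain $Z'$, with $R'$ preceding $R''$, and with $\min R''-\max R'$ as small as possible. Put $u=\max R'$ and $v=\min R''-1$. Some live index between $u$ and $v$ has a domain $Z$ overlapping $Z'$. In particular $u$ and $v$ are $Z$-free.

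Every run with domain $Z$ that has an index between $u$ and $v$ lies entirely between them, since it cannot straddle a live index with domain $Z'$. By minimality there is only one such run; call it $R$. Both $\mu_u$ and $\mu_v$ contain $\partial Z'$, which cuts $Z$. Hence $d_Z(\mu_u,\mu_v)\le c$, as required.

Now apply $(*)$ on either side of $R$. The endpoints of its span are at $d_Z$-distance at most $2ND_{s-1}+c\le D_s$. Applying $(*)$ between consecutive indices of $R$ gives the other inequalities in (3). Set $B_s=R$. The process ends after at most $N$ steps. ∎

Let $B=\{i_1<\dots<i_m\}$ be a block. The standard domains $Y_{i_a}$ lie in one orbit, so they are all the same domain $Y$. Define
$$w_a=p_{i_a}^{-1}p_{i_{a+1}-1}\quad(a<m),\qquad w_m=p_{i_m}^{-1}p_{i_1-1}.$$
These elements lie in $H_Y$, and Proposition 4.1(3) says that $\|w_a\|_Y\le D$. The letters of $B$ satisfy the *block equation*
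$$x_{i_1}w_1\,x_{i_2}w_2\cdots x_{i_m}w_m=1. \tag{4.1}$$
We regard the $w_a$ as fixed coefficients.

**Lemma 4.2.** *Replace each top letter $x_i$ by some $x_i'\in K_{Y_i}$, and put $x_i'=x_i$ at all other indices. If the new letters satisfy every block equation, then $x_1'\cdots x_N'=1$.*

*Proof.* Put $\varepsilon_i=p_{i-1}x_i'p_i^{-1}$, using the old prefixes. Then $\varepsilon_i\in K_{Z_i}$ at top indices, and $\varepsilon_i=1$ elsewhere. Since $p_0=p_N=1$, we have
$$x_1'\cdots x_N'=\varepsilon_1\cdots\varepsilon_N.$$
The block equation for $B$ says that $\varepsilon_{i_1}\cdots\varepsilon_{i_m}=1$.

By Proposition 4.1(2), the factors belonging to $B_1$ commute with the other factors lying between them. They can therefore be gathered and deleted. We then delete $B_2$ in the same way, and continue. ∎

## 5. Equations in a single domain

The goal of this section is the following statement. It assumes only that the coefficients have small displacement. Their word lengths may be arbitrary.

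**Proposition 5.1.** *Let $Y$ be standard. Consider a quadratic system with $n$ symbols, counting each coefficient as one symbol. Suppose its coefficients lie in $H_Y$ and have displacement at most $D$. If the system has a solution in $K_Y$, then it has a solution in $K_Y$ of bounded displacement.*

We first introduce notation for $\xi(Y)\ge1$. Parametrize the circles of $\partial Y$. Let $\Gamma$ be the group of orientation-preserving mapping classes of $Y$, relative to the boundary, that may permute the marked points and the parametrized circles. Let $K\le\Gamma$ be the subgroup fixing every circle and marked point. The quotient $Q=\Gamma/K$ is finite, and inclusion induces a surjection $\iota\colon K\to K_Y$.

Let $Y^\circ$ be the interior of $Y$ with the marked points removed. The kernel of $\Gamma\to\mathrm{Mod}(Y^\circ)$ is the free abelian group $L$ of boundary twists. It is centralized by $K$, and $\Gamma$ permutes its basis. We write $\bar a$ for the image of $a\in\Gamma$.

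Fix $o\in\pi_Y(\mu)$ and put $|a|=d(o,ao)$ in $\mathcal C(Y)$. On $H_Y$, this differs from $\|\cdot\|_Y$ by a bounded amount. Every vertex lies at bounded distance from the orbit $Ko$.

### 5.1 Conjugators

**Lemma 5.2.** *Suppose $a,b,g\in\Gamma$ satisfy $a=gbg^{-1}$ and $|a|,|b|\le D$. Then $a=g'bg'^{-1}$ for some $g'\in gK$ with $|g'|$ bounded.*

*Proof.* The element $a$ moves both $o$ and $go$ by at most $D$. It suffices to find $h\in K$ commuting with $a$ for which $d(o,hgo)$ is bounded. By (F5), there is a bounded $m\ge1$ such that $a^m\in K$ and $\bar a^m$ is pure.

*Case 1: $\bar a$ is pseudo-Anosov.* By (F4), a bounded power of $a^m$ satisfies the hypothesis of (H2). A suitable power of this element serves as $h$.

*Case 2: $\bar a$ is reducible and of infinite order.* There is a proper subdomain $V$ on which $\bar a^m$ is pseudo-Anosov, or else $\bar a^m$ is a nontrivial multitwist and we let $V$ be one of its annuli. By (F2) and (F4), there is a bounded $N$ such that $d_V(v,\bar a^{mN}v)$ exceeds the constant of (F3) for every $v$ cutting $V$.

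Thus any geodesic from a vertex $v$ to $\bar a^{mN}v$ has a vertex that does not cut $V$. It follows that $o$ and $go$ both lie at bounded distance from $\partial V$. We take $h=1$.

*Case 3: $\bar a$ has finite order $r$.* Here $r$ divides $m$. If $Y^\circ$ has punctures, we measure distances to arcs in the arc-and-curve graph. This graph is quasi-isometric to $\mathcal C(Y)$ with universal constants.

A *splice* of two oriented arcs in minimal position is an embedded arc formed from an initial segment of each. If $Y^\circ$ is closed, a splice of two curves in minimal position is a simple closed curve formed from one subarc of each. The two original arcs or curves also count as splices. These are the unicorn arcs of [HPW] and the bicorn curves of [PS].

For any third arc or curve $\gamma$, each splice of $(\alpha,\beta)$ is at universally bounded distance from a splice of $(\alpha,\gamma)$ or of $(\gamma,\beta)$; see [HPW, Lemma 3.3] and [PS, Section 2]. It follows that

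$(\dagger)$ *every splice of $(\alpha,\beta)$ lies within a distance of $\alpha$ that is bounded in terms of $d(\alpha,\beta)$.*

In the closed case, apply the preceding statement repeatedly along a geodesic from $\alpha$ to $\beta$. In the punctured case, first choose for each edge of that geodesic an arc disjoint from, or equal to, each of its two endpoints. Consecutive arcs in the resulting chain are then adjacent or equal to a common vertex of the geodesic, and so are all their splices. Now apply the statement along this chain.

Realize $\bar a$ as an isometry of a complete finite-area hyperbolic metric on $Y^\circ$ [FM]. Let $v$ be a vertex that $a$ moves a bounded distance. We construct an arc or curve $\alpha'$ near $v$ that lies in an invariant graph with boundedly many edges.

In the punctured case, choose an oriented geodesic arc $\alpha$ disjoint from $v$. Grow an initial ray $J\subset\alpha$ out of its cusp. Stop when $J$ first meets one of the rays $\bar a^iJ$, $0<i<r$. If this never happens, take $J=\alpha$.

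In the closed case, let $\alpha=v$ and grow a segment $J\subset\alpha$ from a point. Stop when $J$ first meets, in at least two points, a translate of $J$ on a different geodesic, or when $J=\alpha$.

In either case, two translates of $J$ on different geodesics meet in at most three points. So $\bigcup_i\bar a^iJ$ is an invariant graph with boundedly many edges. It contains a splice $\alpha'$ of $\alpha$ and some $\bar a^i\alpha$, possibly $\alpha$ itself. By $(\dagger)$, the distance from $v$ to $\alpha'$ is bounded.

Extend the image of this graph to a triangulation of the quotient orbifold, with the cone points and punctures among its vertices. This requires boundedly many triangles. Its lift is an invariant triangulation of $Y^\circ$ of bounded size, in which $\alpha'$ is an edge path. The combinatorial type of this data, with the punctures labelled, determines the pair $(\bar a,\alpha')$ up to the action of $K$. So all pairs obtained in this way lie in at most $M$ orbits of $K$, where $M$ is bounded and $K$ acts on the first entry by conjugation.

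Now choose $g$ with $|g|$ minimal among the conjugators in its coset. By thinness of quadrilaterals, $a$ moves each vertex of a geodesic from $o$ to $go$ a bounded distance. Suppose $|g|$ is large, and apply the construction to $M+1$ widely spaced vertices of this geodesic. Two of them, $v$ and a later vertex $v'$, give pairs in the same orbit. Hence there is $h\in K$ such that $\bar h$ commutes with $\bar a$ and $d(v,hv')$ is bounded independently of the spacing.

We correct $h$ so that it commutes with $a$. Write $hah^{-1}=za$ with $z\in L$. Since $a^r\in L$ commutes with $h$, we have $(za)^r=a^r$. In additive notation this reads
$$z+a\cdot z+\dots+a^{r-1}\cdot z=0.$$
So the coordinates of $z$ sum to zero on each $a$-orbit of boundary circles. Therefore $z=a\cdot z_1-z_1$ for some $z_1\in L$. The element $z_1h$ commutes with $a$ and acts on $\mathcal C(Y)$ as $h$ does.

If the spacing exceeds the bound on $d(v,hv')$, then
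$$|z_1hg|\le d(o,v)+d(v,hv')+d(v',go)<|g|.$$
This contradicts minimality, so $|g|$ is bounded. ∎

### 5.2 Diagrams

**Lemma 5.3.** *Consider one quadratic equation over $\Gamma$ with $n$ symbols, whose coefficients $w$ satisfy $|w|\le D$. If it has a solution in $K$, then it has a solution in $K$ with $|x|$ bounded for every variable $x$.*

*Proof.* Insert a trivial coefficient if there is none. Write the equation around a polygon, and glue the two sides belonging to each variable. The result is a compact connected surface $P$, possibly nonorientable, whose boundary edges are the occurrences of coefficients. Let $n_0$ be the number of variables.

A *diagram* is a cell structure on $P$ with these boundary edges, together with labels in $\Gamma$ on the oriented interior edges, such that the word around every face equals $1$. Its *cost* is $\sum_e(|x_e|+1)$, summed over the interior edges. Its *shape* is the isomorphism type of the cell structure, recording the names of the boundary edges and the image in $Q$ of each label. The given solution is a diagram with one face. We call its shape the *initial shape*.

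We allow the following moves on diagrams, and the induced moves on shapes:

- subdivide an interior edge and factor its label;
- erase an interior vertex of valence two and multiply the labels;
- erase an interior vertex of valence one together with its edge;
- add an edge across a face, with the label that the face forces;
- erase an edge that separates two distinct faces.

Suppose a move takes a shape $\sigma$ to $\sigma'$. Then *any* diagram of shape $\sigma'$ yields a diagram of shape $\sigma$. To undo the five moves, we respectively multiply labels, split off a fixed coset representative, insert a fixed coset representative, forget an edge, or restore the forced label. When the number of edges is bounded, each new label is a product of boundedly many old labels, coefficients and coset representatives, or their inverses.

Call a shape *reachable* if moves lead to it from the initial shape through shapes with at most $3n_0+6$ interior edges. The number of such shapes is bounded. A shortest sequence of moves to a reachable shape therefore has bounded length. Undoing that sequence, we see that it suffices to find a diagram of reachable shape and bounded cost.

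Choose a diagram of least cost among those with one face and reachable shape. It has no interior vertex of valence less than three, since erasing one lowers the cost. If a one-face diagram has $V$ interior vertices and $E$ interior edges, then
$$E=V+1-\chi(P).$$
The initial diagram shows that $1-\chi(P)\le n_0$. For our diagram $3V\le2E$, and so $E\le3n_0$.

For each edge with label $x$, choose a geodesic from $o$ to $xo$, and use it to parametrize the edge. Translates of these geodesics develop the face into a closed geodesic polygon in $\mathcal C(Y)$ with boundedly many sides. Take $\kappa\ge1$ as in (H1), and enlarge it so that every point of $\mathcal C(Y)$ is within $\kappa$ of $\Gamma o$. We can then subdivide an edge at any chosen point, using an orbit point within $\kappa$ of it. Each subdivision raises the cost by at most $3\kappa$. Put $\Lambda=30\kappa$.

Suppose an interior edge has a label $x$ with $|x|$ very large. By (H1), a long interval $I$ on one of its sides is matched with an interval $I'$ on another side. The boundary edges have length at most $D$, so $I'$ also belongs to an interior edge. Regard $I$ and $I'$ as subsets of the edges of $P$, and let $\theta\colon I\to I'$ be the matching isometry.

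*Case 1: some interval $J\subset I$ of length $\Lambda$ is disjoint from $\theta(J)$.* Subdivide at the endpoints of $J$ and $\theta(J)$, and add two edges joining matched endpoints. The matched intervals run in opposite directions around the face, so the new edges do not cross. They cut out a rectangular face whose other sides are $J$ and $\theta(J)$.

The edge $J$ occurs only once on this rectangle, so it separates two distinct faces. Erase $J$. Then erase one more edge, between the two remaining faces, to return to a single face.

The subdivisions cost at most $12\kappa$, and the two new edges cost at most $8\kappa$. Erasing $J$ saves at least $\Lambda-2\kappa$. At most six edges were added along the way, so the new shape is reachable. This contradicts minimality.

*Case 2: there is no such $J$.* Then $I$ and $I'$ lie on the same edge. The map $\theta$ is not a reflection of that edge, since we could then take $J$ on one side of its center. So $\theta$ is a translation, by a distance at most $\Lambda$. In particular the edge occurs once as $x$ and once as $x^{-1}$.

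Factor $x=x_1x_2x_3$, where $x_2$ corresponds to the interval $I\cap I'$. The face relation takes the form
$$x_1x_2x_3\,U\,x_3^{-1}x_2^{-1}x_1^{-1}\,U'=1.$$
Put $b=x_3Ux_3^{-1}$ and $a=x_1^{-1}U'^{-1}x_1$, so that $a=x_2bx_2^{-1}$. The numbers $|a|$ and $|b|$ are the distances between corresponding ends of the two copies of $x_2$ in the polygon. Both are at most $\Lambda+3\kappa$.

Lemma 5.2 gives $x_2'\in x_2K$ with $a=x_2'bx_2'^{-1}$ and $|x_2'|$ bounded. Replacing $x$ by $x_1x_2'x_3$ gives a diagram of the same shape, and
$$|x_1x_2'x_3|\le |x|-\operatorname{length}(I\cap I')+2\kappa+|x_2'|.$$
If $I$ is longer than a computable threshold, this lowers the cost, which is again a contradiction.

Hence every label in the minimal diagram is bounded, and so is its cost. ∎

*Proof of Proposition 5.1.* First let $Y$ be an annulus with twist $T$. Then $H_Y$ centralizes $K_Y=\langle T\rangle$. Writing each variable as a power of $T$ turns each equation into a linear equation $\sum\pm n_x=e$. Here $T^{-e}$ is the product of the coefficients of that equation, so $|e|$ is bounded by (F2). A solvable integer linear system of bounded size with bounded entries has a bounded solution.

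Now let $\xi(Y)\ge1$. For each coefficient $w$, choose a restriction $\widehat w\in\Gamma$ of $w$ to $Y$. It acts on $\mathcal C(Y)$ as $w$ does, and
$$\iota(\widehat wk\widehat w^{-1})=w\,\iota(k)\,w^{-1}\qquad(k\in K).$$
Lift the given solution to $K$. On this lift, each lifted equation evaluates to some $z\in\Gamma$ that acts trivially on $\mathcal C(Y)$. Append $z^{-1}$ to that equation as a further coefficient.

Every solution in $K$ of this new system maps under $\iota$ to a solution of the old one. To see this, move all the coefficients in an equation to the right. What remains is a product of conjugates of variables. It lies in $K$ and has the same value for all solutions, and we apply $\iota$ to it.

Finally, if a variable occurs in two different equations, solve one of them for it and substitute into the other. Repeat until no two equations share a variable, and apply Lemma 5.3 to each. The eliminated variables are words of bounded length in the remaining variables and the coefficients, so they have bounded displacement. They lie in $K$, because their images in $Q$ are the same as in the given solution. ∎

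## 6. Short solutions

We can now lower the level of all the paths in a solution at once.

**Proposition 6.1.** *Let $j\ge0$. Suppose a quadratic system of length $n$ over $G$ has a solution in which each variable is a product of at most $\ell$ $j$-letters. Then it has a solution in which each variable is a product of boundedly many $(j-1)$-letters.*

*Proof.* Spell the coefficients in $A$ and substitute the given words for the variables. Each equation becomes a closed path in $j$-letters of bounded length. Partition each of these paths into blocks by Proposition 4.1.

Regard each top letter in the word for a variable as a new unknown, ranging over its group $K_Y$. Since the variable occurs twice, the unknown occurs at exactly two top indices, possibly inverted. Every top index lies in exactly one block. Hence, for each standard $Y$ of level $j$, the block equations (4.1) belonging to $Y$ form a quadratic system. This system has bounded size, and its coefficients lie in $H_Y$ and have bounded displacement. The original letters solve it.

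By Proposition 5.1, each of these systems has a solution in $K_Y$ of bounded displacement. Substitute these solutions for the top letters. By Lemma 4.2, all the original equations still hold. By Lemma 3.3, each new top letter is a product of boundedly many $(j-1)$-letters. ∎

**Theorem 6.2.** *There is a computable function $f$ with the following property. If a quadratic system of length $n$ over $\mathrm{Mod}(S)$ has a solution, then it has a solution in which every variable has word length at most $f(S,n)$. Hence solvability is decidable, uniformly in $S$.*

*Proof.* The subgroup $K_S$ has finite index in $G$. So every element of $G$ is the product of an element of $K_S$ and a word of bounded length in $A$. Any solution therefore satisfies the hypothesis of Proposition 6.1 with $j=\xi(S)$ and $\ell$ bounded.

Apply that proposition for $j=\xi(S),\dots,1,0$. We obtain a solution in which each variable is a word of bounded length in $A$. To decide solvability, test all such words using the solution to the word problem. ∎

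## 7. Positive factorizations

**Corollary 7.1.** *There is an algorithm which, given $n$ and $\beta\in B_n$, decides whether $\beta$ is quasipositive.*

*Proof.* The cases $n\le2$ are immediate. For $n\ge3$, the group $B_n$ is the mapping class group of a disk with $n$ marked points. Let $k$ be the exponent sum of $\beta$. If $k\le0$, then $\beta$ is quasipositive exactly when it is trivial. Otherwise it is quasipositive exactly when the quadratic equation
$$(x_1\sigma_1x_1^{-1})\cdots(x_k\sigma_1x_k^{-1})\,\beta^{-1}=1$$
has a solution. Theorem 6.2 decides this, and produces a factorization when there is one. ∎

Below, all twists are about homotopically nontrivial curves.

**Corollary 7.2.** *Let $F$ be a surface with boundary. Given $\varphi\in\mathrm{Mod}(F)$ and $k$, one can decide whether $\varphi$ is a product of $k$ right-handed Dehn twists. If $F$ has genus at most one, one can decide whether $\varphi$ is a product of any number of them.*

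*Proof.* If $\xi(F)\le0$, then $\mathrm{Mod}(F)$ is free abelian on its nontrivial twists and there is nothing to prove. In general there are finitely many conjugacy classes of twists, so the first question is a finite disjunction of quadratic equations.

For the second question, it suffices to find a computable homomorphism to $\mathbb Z$ that is positive on every right-handed twist, since this bounds $k$.

In genus zero, fix one boundary circle. For each other circle, cap off all but these two, which gives a homomorphism to the mapping class group $\mathbb Z$ of an annulus. The sum of these homomorphisms has the required property.

In genus one, cap off all circles but one and take the exponent sum in the resulting group $B_3$. Then sum over the choice of circle. A nonseparating twist has value $1$ in each term. A separating twist has value $0$ or $12$ in each term, and has value $12$ for any circle on its planar side. ∎

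**Corollary 7.3.** *One can decide whether the contact manifold supported by a given planar open book is Stein fillable.*

*Proof.* By Wendl's theorem [Wen], together with [LP, AO], such a manifold is Stein fillable if and only if the monodromy of the given open book is a product of right-handed twists. Apply Corollary 7.2. ∎

**Corollary 7.4.** *Commutator length is computable on the commutator subgroup of $\mathrm{Mod}(S)$. Given $g\ge2$, $h$ and $k$, one can decide whether there is a relatively minimal genus $g$ Lefschetz fibration with $k$ critical points over the closed oriented surface of genus $h$.*

*Proof.* The equation $[x_1,y_1]\cdots[x_h,y_h]=\varphi$ is quadratic, and we test it for $h=0,1,2,\dots$. For the second statement, replace $\varphi$ by a product of $k$ unknown conjugates of twists, and run over their finitely many types. ∎

**Remark 7.5.** We can now return to the contact cut graph. Suppose $\varphi$ is the monodromy of an allowable Lefschetz fibration with fiber $F$ and $k$ critical points. Theorem 6.2 gives a computable finite list of candidate factorizations, at least one of which is valid. Each valid one can be converted into an oriented path as in [CIMSSW, Section 5]. So $\varphi$ is represented by an oriented path with $k$ edges of type 1, whose number of type 0 edges is bounded by a computable function of $F$, $k$ and the word length of $\varphi$.

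We close with three questions that our argument does not answer. In genus at least two, a mapping class can have arbitrarily long positive factorizations [BMV], so the proof of Corollary 7.2 does not remove the dependence on $k$.

**Question 7.6.** Is it decidable whether a mapping class of a surface with boundary and genus at least two is a product of right-handed twists?

The quadratic hypothesis is essential only in Section 5. A version of Proposition 5.1 for arbitrary systems would therefore give a positive answer to the next question.

**Question 7.7.** Is the solvability of arbitrary finite systems of equations in $\mathrm{Mod}(S)$ decidable?

Finally, our bound is far too large for practical use.

**Question 7.8.** For fixed $n$, does every quasipositive $n$-braid have a quasipositive factorization whose length is polynomial in the length of the braid?
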